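# The order of growth of higher Painlevé transcendents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shimomura's conjecture that every solution of the $g$-th equation of the first Painlevé hierarchy has order $(2g+3)/(g+1)$. We also prove that for $g\ge2$ every non-rational solution of the $g$-th equation of the second hierarchy has order $(2g+1)/g$. In both cases we obtain matching upper and lower bounds at all large radii. The results follow from theorems on string equations of arbitrary coprime orders.

## 1. Introduction

Write $\partial=d/dx$. Define differential polynomials $\mathcal L_l[u]$, without constant term for $l\ge1$, by
$$\mathcal L_0=\tfrac12,\qquad \partial\mathcal L_{l+1}=(\partial^3+4u\partial+2u')\mathcal L_l .$$
Up to rescaling, the first and second Painlevé hierarchies consist of the following equations of order $2g$:
$$\mathcal L_{g+1}[u]+\sum_{l=1}^{g}s_l\,\mathcal L_l[u]=x, \tag{I}$$
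$$(\partial+2w)\Big(\mathcal L_g+\sum_{l=1}^{g-1}s_l\,\mathcal L_l\Big)[w'-w^2]=xw+\alpha . \tag{II}$$
The parameters $s_l,\alpha\in\mathbb C$ are arbitrary. We write $T(r,f)$ for the Nevanlinna characteristic and $\bar n(r,f)$ for the number of distinct poles in $|x|\le r$.

### Previous results

For $g=1$ the growth is known from work of Shimomura, Steinmetz, and Hinkkanen and Laine [5, 15, 17, 18]. First Painlevé transcendents have order $5/2$, and second Painlevé transcendents have order $3$ or $3/2$.

For general $g$, Shimomura [14] proved the Painlevé property of the first hierarchy; see also Miwa's theorem [8]. In [16] he proved that its meromorphic solutions have order at least $(2g+3)/(g+1)$, and conjectured equality. For the second hierarchy, Sasaki [11] obtained lower estimates under an additional condition. I know of no earlier proof, for either hierarchy and any $g\ge2$, that all solutions have finite order.

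### New results

**Theorem A.** *There are constants $0<c<C$, depending only on $g$, with the following properties.*

1. *Let $g\ge1$ and $\rho=(2g+3)/(g+1)$. Every local solution $u$ of (I) extends meromorphically to $\mathbb C$, and for all large $r$,*
$$cr^\rho\le \bar n(r,u)\le Cr^\rho,\qquad cr^\rho\le T(r,u)\le Cr^\rho .$$
2. *Let $g\ge2$ and $\rho=(2g+1)/g$. Every local solution of (II) extends meromorphically to $\mathbb C$, and either is rational or satisfies the same bounds.*

To state the general results, fix coprime integers $p,q\ge2$ and $m\in\{0,1\}$. A **string pair** consists of operators with holomorphic coefficients on a disc,
$$Q=\partial^p+u_2\partial^{p-2}+\dots+u_p,\qquad P=\partial^q+v_1\partial^{q-1}+\dots+v_q,$$
such that $[Q,P]=\hbar Q^m$ for a constant $\hbar$. For $m=0$ this is the string equation of the $(p,q)$ minimal model. Put
$$N=p+q-pm,\qquad \rho=\frac{2N}{N-1}.$$
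From now on, $c$ and $C$ denote positive constants that depend only on $p,q$ and may change from line to line.

**Theorem B.** *Let $\hbar=1$. Every coefficient $a$ of a string pair extends meromorphically to $\mathbb C$, has poles only at poles of $u_2$, and satisfies $T(r,a)\le Cr^\rho$ for all large $r$. The KP tau function of the pair, restricted to $t_k=0$ for $k\ge N$, is entire and satisfies*
$$\log|\tau(t_1,\dots,t_{N-1})|\le C\sum_{k<N}|t_k|^{2N/(N-k)}+O(1).$$

**Theorem C.** *Let $\hbar=1$. Then $\bar n(r,u_2)\ge cr^\rho$ for all large $r$ in each of these cases:*

1. *$m=0$;*
2. *$m=1$, $p=2$, $q\ge5$, and $u_2$ is not rational.*

Thus $u_2$ has order exactly $2(p+q)/(p+q-1)$ for every solution of the $(p,q)$ string equation. For the $(3,4)$ equation of the Ising model [4], the order is $7/3$.

### Method

We start from the correspondence of Alameddine, Hayford and Marchal [1, §§4–5] between the KP and isomonodromic descriptions of (I). A finite jet of the solution determines a polynomial Lax matrix, whose expansion at infinity recovers the KP times. For general $(p,q)$, the Lax matrices go back to Moore [9], and the Grassmannian viewpoint goes back to Kac and Schwarz [7].

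We use this correspondence to transfer estimates. The Lax matrix gives a Gevrey bound for the formal wave function at a single point. On the KP side, that bound makes Sato's expansion of $\tau$ converge everywhere, with the sharp order. The lower bounds combine this estimate with rescaling arguments in the manner of Zalcman [20], Poláčik, Quittner and Souplet [10], and Steinmetz [18].

## 2. The Lax matrix and a Gevrey estimate

Give $u_j^{(l)}$ and $v_j^{(l)}$ weight $j+l$, and give $\hbar$ weight $N$. String pairs are preserved by the scaling that replaces each coefficient $a(x)$ of weight $j$ by $\kappa^{-j}a(x_0+x/\kappa)$, and $\hbar$ by $\kappa^{-N}\hbar$. Define the size of the pair at $x$ by
$$S(x)=\max_{j+l\le p+q}\Big\{|u_j^{(l)}(x)|^{1/(j+l)},\ |v_j^{(l)}(x)|^{1/(j+l)}\Big\}.$$

### Dressing

Fix a base point $x_0$. There is a unique operator $W=1+\sum_{k\ge1}W_k(x)\partial^{-k}$ with $Q=W\partial^pW^{-1}$ and $W_k(x_0)=0$. Its coefficients are found by successive integration.

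We have $[\partial^p,W^{-1}PW]=\hbar\partial^{pm}$, and the centralizer of $\partial^p$ consists of the operators with constant coefficients. Hence
$$W^{-1}PW=f(\partial)+\frac\hbar p(x-x_0)\partial^{q+1-N},\qquad f(z)=\sum_{n\ge0}F_nz^{q-n},\quad F_0=1. \tag{1}$$
The wave function $\psi=We^{(x-x_0)z}$ therefore satisfies
$$Q\psi=z^p\psi,\qquad P\psi=\Big(f(z)+\frac\hbar p z^{q+1-N}\partial_z\Big)\psi . \tag{2}$$
Conjugating (1) by $W$ and taking differential parts gives
$$P=\sum_{n=0}^qF_n\,(Q^{(q-n)/p})_++\frac{m\hbar}p(x-x_0)\partial . \tag{3}$$

Write $F_n(x_0)$ to show the dependence on the base point. Changing the base point multiplies $W$ on the right by a series $1+O(\partial^{-1})$ with constant coefficients. Conjugation by this series changes (1) only in orders at most $q-1-N$. Consequently,
$$F_n(x)\quad(1\le n\le N,\ n\ne N-1)\qquad\text{and}\qquad F_{N-1}(x)-\frac{\hbar x}p\qquad\text{are constant.} \tag{4}$$

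### The Lax matrix

Repeated division by $Q$ gives unique expressions
$$\partial^jP=\sum_{k=0}^{p-1}\sum_{l\ge0}a_{jkl}(x)\,\partial^kQ^l,\qquad 0\le j<p .$$
Each $a_{jkl}$ is a universal differential polynomial of weight $q+j-k-pl$. It equals $1$ if this weight is zero, and $0$ if the weight is negative. The Lax matrix is $\mathcal A(x,\lambda)_{jk}=\sum_l a_{jkl}(x)\lambda^l$.

Let $\mathbf 1=(1,\dots,1)^T$ and $J=\operatorname{diag}(0,\dots,p-1)$. Set
$$y(z)=\big(z^{-j}\partial^j\psi(x_0,z)\big)_{j=0}^{p-1}=\sum_{n\ge0}y_nz^{-n},\qquad B(z)=z^{-q}z^{-J}\mathcal A(x_0,z^p)z^J=\sum_{n=0}^{p+q-1}B_nz^{-n}.$$
Then $y_0=\mathbf 1$, and the zeroth component of $y_n$ vanishes for $n\ge1$. The entries of $B_n$ have weight $n$. The matrix $B_0$ is the permutation matrix of $j\mapsto j+q \bmod p$. Equation (2) becomes
$$By=z^{-q}f\,y+\frac\hbar p z^{-N}(J+z\partial_z)y. \tag{5}$$

**Lemma 1.** *$F_n$ and the components of $y_n$ are universal polynomials of weight $n$ in $\hbar$ and the jets that occur in $S(x_0)$. If $\hbar=1$, then*
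$$|y_n|\le C^n\gamma_n\quad(n\ge1),\qquad\text{where }\ \gamma_n=\big(S(x_0)^N+n\big)^{n/N},\quad\gamma_0=1 .$$

*Proof.* With $y_n=0$ for $n<0$, the coefficient of $z^{-n}$ in (5) gives
$$(B_0-I)y_n-F_n\mathbf 1=-\sum_{k=1}^nB_ky_{n-k}+\sum_{k=1}^{n-1}F_ky_{n-k}+\frac\hbar p(J-n+N)y_{n-N}.$$
The map $(\eta,\beta)\mapsto(B_0-I)\eta-\beta\mathbf 1$ is invertible on pairs for which the zeroth component of $\eta$ vanishes. Indeed, for an element of its kernel, summing components gives $\beta=0$. Since $\gcd(p,q)=1$, the permutation $B_0$ is a single cycle, so $\eta\in\mathbb C\mathbf 1$ and hence $\eta=0$. The first assertion follows by induction.

Let $\hbar=1$ and $S=S(x_0)$. We have $|B_k|\le CS^k$, and
$$S^k\gamma_{n-k}\le\gamma_n,\qquad \gamma_k\gamma_{n-k}\le\gamma_n,\qquad n\gamma_{n-N}\le\gamma_n\quad(n\ge N).$$
Put $\mu_0=1$ and $\mu_n=\max(|y_n|,|F_n|)/\gamma_n$. Then
$$\mu_n\le C\Big(\sum_{k=0}^{n-1}\mu_k+\sum_{k=1}^{n-1}\mu_k\mu_{n-k}\Big).$$
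So $\sum_{n\ge1}\mu_n\xi^n$ is majorized by the solution of
$$\hat\mu=C\Big(\frac{\xi(1+\hat\mu)}{1-\xi}+\hat\mu^2\Big),\qquad\hat\mu(0)=0.$$
This solution is analytic at $0$ by the implicit function theorem. ∎

If $m=1$, then $P$ preserves $\ker Q$. In the coordinates given by Cauchy data at $x$, it acts by the matrix $\mathcal A(x,0)$. Therefore
$$E_j=\operatorname{tr}\mathcal A(x,0)^j,\qquad 1\le j\le p,$$
is independent of $x$. It has weight $qj$.

We call $\hbar,F_1,\dots,F_N$, together with $E_1,\dots,E_p$ when $m=1$, the **invariants** of the pair.

## 3. The tau function is entire

We use the following standard part of Sato's formal theory [2, 3, 12, 13].

Let $W=1+\sum W_k\partial^{-k}$ have coefficients in $\mathbb C[[x-x_0]]$, and put $L=W\partial W^{-1}$. Let $H\subset\mathbb C((z^{-1}))$ be the span of all $x$-derivatives of $We^{(x-x_0)z}$ at $x_0$. It has a unique basis of the form
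$$z^a+\sum_{b\ge0}A_{ab}z^{-b-1},\qquad a\ge0.$$
Define $h_n(t)$ by $\exp\sum_{k\ge1} t_kz^k=\sum_n h_n(t)z^n$, and put
$$G_{ab}(t)=-\sum_{i=0}^bh_{a+1+i}(t)\,h_{b-i}(-t).$$
The KP tau function is the formal power series
$$\tau(t)=\sum_{d\ge0}\ \sum_{\substack{a_1>\dots>a_d\ge0\\ b_1>\dots>b_d\ge0}}\det(A_{a_ib_j})\,\det(G_{a_ib_j}(t)),\qquad\tau(0)=1. \tag{6}$$
This is its Schur expansion, written using Giambelli's formula. Along $t=(x-x_0,0,0,\dots)$, each partial derivative of $\log\tau$ of order at least two is a universal differential polynomial in the coefficients of $L$. In particular, with $\partial_k=\partial/\partial t_k$,
$$\partial_1\partial_k\log\tau=\operatorname{res}L^k, \tag{7}$$
where $\operatorname{res}$ denotes the coefficient of $\partial^{-1}$.

Write $\tau_{x_0}$ for the series attached to the operator $W$ of Section 2. We set $t_k=0$ for $k\ge N$, after taking any indicated derivative.

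**Proposition 2.** *Let $\hbar=1$, $R\ge \max(1,S(x_0))$ and $1\le M\le R^N$. On the set $\sum_{k<N}|t_k|R^k\le M$, the series (6) converges absolutely and uniformly, and*
$$|\tau_{x_0}(t)|\le e^{CM^2}.$$
*For $k\le p+q$, the same holds for the termwise derivative $\partial_k\tau_{x_0}$, with the bound $R^ke^{CM^2}$.*

*Proof.* Put $\omega_n=(1+n/M)^n$. Then $\omega_1\le2$, and
$$\omega_i\omega_j\le\omega_{i+j}\le e^{i+j}\omega_i\omega_j,\qquad \gamma_n\le R^n\omega_n^{1/N}.$$
In the next two steps, $n=a+b+1$.

*The entries $A_{ab}$.* The operators $\partial^jQ^l$ with $0\le j<p$ are monic, and there is one of each order. So $H$ has a basis consisting of the series $\partial^jQ^l\psi(x_0,z)$. Each is $z^{pl+j}$ times the $j$-th component of $y(z)$.

Triangular elimination expresses $A_{ab}$ as a signed sum over certain compositions $n=k_1+\dots+k_s$. Each summand is a product of components of $y_{k_1},\dots,y_{k_s}$. There are at most $2^n$ compositions. Lemma 1 and $\gamma_i\gamma_j\le\gamma_{i+j}$ give
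$$|A_{ab}|\le C^n\gamma_n\le(CR)^n(\omega_a\omega_b)^{1/N}. \tag{8}$$

*The entries $G_{ab}$.* Let $R'=R(1+n/M)^{1/(N-1)}$. Then $\sum_{k<N}|t_k|R'^k\le M+n$. Cauchy's estimate gives $|h_i(\pm t)|\le e^{M+n}R'^{-i}$ for every $i$. Hence
$$|G_{ab}|\le ne^{2M+2n}R'^{-n}\le e^{2M}(C/R)^n(\omega_a\omega_b)^{-1/(N-1)}. \tag{9}$$

*Summation.* Put $\delta=\frac1{N-1}-\frac1N>0$. Since the $a_i$ are distinct, $d!\le\prod(a_i+1)\le2^{\sum a_i}$, and likewise for the $b_i$. Expand both determinants in a term of (6) and apply (8) and (9). The powers of $R$ cancel, and the term is bounded by
$$\prod_{i=1}^d\beta_{a_i}\beta_{b_i},\qquad \beta_a=e^MC_1^{a+1}\omega_a^{-\delta},$$
for a constant $C_1\ge1$.

Choose $K$ with $(1+K)^\delta\ge eC_1$. For $a\ge KM$ we have $\beta_a\le C_1e^{M-a}$. For $a<KM$ we have $\beta_a\le e^MC_1^{KM+1}$. Thus $\beta_a\le e^{C_2M-a}$ for all $a$. The sum of the absolute values in (6) is at most
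$$\prod_{a\ge0}\big(1+e^{C_2M-a}\big)^2\le e^{CM^2}.$$

*Derivatives.* We have $\partial_kh_i=h_{i-k}$ and $R'^k\le R^k(1+n)^k\le R^kC^n$. So $\partial_kG_{ab}$ satisfies the final bound in (9) with an extra factor $R^k$. Differentiating a determinant produces $d\le2^{\sum a_i}$ determinants, each with one differentiated row. The same summation applies. ∎

**Proof of Theorem B.** Given $t$, apply Proposition 2 with
$$R=\max\Big\{1,\ S(x_0),\ \max_{k<N}(N|t_k|)^{1/(N-k)}\Big\},\qquad M=R^N.$$
This proves the assertion about $\tau$. It also shows that along $t=(x-x_0,0,\dots)$, the functions $\tau$ and $\partial_k\tau$ for $k<p$ are entire in $x$. They are bounded by $\exp(C|x|^\rho)$ for large $|x|$.

For $1\le k<p$,
$$\operatorname{res}Q^{k/p}=\frac kp\,u_{k+1}+(\text{a differential polynomial of weight }k+1\text{ in }u_2,\dots,u_k). \tag{10}$$
By (3), (7) and (10), every coefficient of $Q$ and $P$ has the form $E/\tau^D$. Here $E$ is a polynomial in $x$, $\tau$, the $\partial_k\tau$, and their $x$-derivatives. Its degree and $D$ are bounded in terms of $p,q$. This gives the meromorphic continuation and the bound on $T(r,a)$.

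Finally, $u_2=p(\log\tau)''$, so the poles of $u_2$ are exactly the zeros of $\tau$ on this line. ∎

Call $x$ **regular** if it is not a pole of $u_2$. For regular $x_0,x_1$,
$$\tau_{x_1}(t)=e^{\text{affine function of }t}\ \tau_{x_0}(t_1+x_1-x_0,t_2,\dots,t_{N-1}). \tag{11}$$
Indeed, the universal formulas for the derivatives of $\log\tau_{x_0}$ persist under analytic continuation in $x$. So the logarithms of the two entire functions have the same derivatives of order at least two at $t=0$.

## 4. Solutions with few poles

We first study pairs with constant coefficients and $\hbar=0$, regarded as pairs of polynomials in a variable $\zeta$. Let $\mathcal V_X$ be the affine algebraic set of such pairs for which $F_{N-1}=X/p$ and all other invariants vanish.

**Lemma 3.** *We have $\mathcal V_0=\{(\zeta^p,\zeta^q)\}$. If $(Q_X,P_X)\in\mathcal V_X$ is a holomorphic family on a disc about $X=0$, then each coefficient whose weight is not divisible by $N-1$ vanishes identically.*

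*Proof.* For constant coefficients, $\psi=e^{(x-x_0)\zeta(z)}$, where $Q(\zeta(z))=z^p$ and $\zeta(z)=z+O(z^{-1})$. Hence $f(z)=P(\zeta(z))$.

On $\mathcal V_0$ this gives $P=Q^{q/p}(1+O(\zeta^{-N-1}))$. Therefore the polynomial
$$D=pQP'-qPQ'=PQ\,\big(\log(P^p/Q^q)\big)'$$
is $O(\zeta^{pm-2})$. If $m=0$, then $D=0$. If $m=1$, the conditions $E_j=0$ say that $P$ is nilpotent on $\ker Q$. So $P$ vanishes at every root of $Q$. Then $Q$ divides $D$, and again $D=0$.

Thus $P^p=Q^q$. Coprimality gives $Q=(\zeta-a)^p$, and $a=0$ because $Q$ has no $\zeta^{p-1}$ term.

The set $\mathcal V_1$ is bounded. Otherwise we could rescale an unbounded sequence to have $S=1$ and obtain, in the limit, a point of $\mathcal V_0$ with $S=1$. A bounded complex affine algebraic set is finite.

Let $U(X)$ be a coefficient of weight $j$ in the given family. By scaling, $U(X)^{N-1}/X^j$ takes finitely many values for $X\ne0$, so it is constant. Comparing orders of vanishing at $0$ shows that the constant is zero unless $N-1$ divides $j$. ∎

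**Lemma 4.** *Suppose a string pair is holomorphic near the closed disc $|x-x_0|\le1/R$, and every invariant of weight $k$ is bounded there by $R^k$. Then $S(x_0)\le CR$.*

*Proof.* By scaling, take $R=1$ and $x_0=0$. Suppose there are such pairs with $S_\nu(0)\to\infty$. Let $x_\nu$ maximize $(1-|x|)S_\nu(x)$ on the closed disc, and put $\kappa_\nu=S_\nu(x_\nu)$. Then $(1-|x_\nu|)\kappa_\nu\to\infty$, and $S_\nu\le2\kappa_\nu$ on $|x-x_\nu|\le(1-|x_\nu|)/2$.

Rescale by $\kappa_\nu$ about $x_\nu$. The new pairs have $S(0)=1$, and $S\le2$ on discs that exhaust $\mathbb C$. Their invariants tend to zero. By the theorems of Montel and Liouville, a subsequence converges to a pair with constant coefficients. The limit lies in $\mathcal V_0$ and has $S=1$, contrary to Lemma 3. ∎

Now let $\hbar=1$. Fix one tau function of the pair, translated so that $t_1=x$. For $k<N$, put $\ell_k(x)=\partial_k\log\tau(x,0,\dots,0)$. By (7), $\ell_k'=\operatorname{res}Q^{k/p}$.

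The next estimate holds however many poles lie between the two points.

**Lemma 5.** *Let $R\ge1$. Suppose $x_0,x_1$ are regular, $S(x_0),S(x_1)\le R$, and $|x_1-x_0|\le R^{N-1}$. Then*
$$|\ell_k(x_1)-\ell_k(x_0)|\le CR^{k+1}|x_1-x_0|\qquad(k<N).$$

*Proof.* Put $\|t\|=\sum_{k<N}|t_k|R^k$ and $d=R|x_1-x_0|$.

By Proposition 2 with $M=1$, we have $|\tau_{x_0}|\le C$ on $\|t\|\le1$. Since $\tau_{x_0}(0)=1$, there is a constant $c_0>0$ such that $|\tau_{x_0}-1|\le\frac12$ on $\|t\|\le2c_0$. Cauchy's estimate for $\partial_1\partial_k\log\tau_{x_0}$ proves the lemma when $d\le c_0$.

Suppose $d>c_0$, and put $M=\max(1,d)\le R^N$. The functions $\phi_i=\log|\tau_{x_i}|$ are plurisubharmonic and vanish at $0$. Proposition 2, applied with $3R$ and $3^NM$, gives $\phi_i\le CM^2$ on $\|t\|\le3M$. The mean of $\phi_i$ over this balanced ball is nonnegative. So the mean of $|\phi_i|$ is at most $CM^2$.

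By (11),
$$\phi_0(t_1+x_1-x_0,t_2,\dots)-\phi_1(t)=\text{const}+\operatorname{Re}\sum_k\delta_kt_k,$$
where
$$\delta_k=\ell_k(x_1)-\ell_k(x_0)+\partial_k\tau_{x_0}(0)-\partial_k\tau_{x_1}(0).$$
This affine function has mean absolute value at most $CM^2$ on $\|t\|\le M$. In the variables $t_kR^k/M$ the ball is fixed, and all norms on affine functions are equivalent. Hence $|\delta_k|\le CMR^k$.

Finally, $|\partial_k\tau_{x_i}(0)|\le CR^k$ by Proposition 2, and $M\le Cd$. The lemma follows. ∎

Consider a sequence of string pairs with $\hbar=1$, together with numbers $R_\nu\to\infty$. Put $r_\nu=R_\nu^{N-1}$, so that $r_\nu^\rho=R_\nu^{2N}$. Call the sequence **sparse** if the following hold for the $\nu$-th pair:

- $\bar n(r_\nu,u_2)=o(R_\nu^{2N})$;
- each constant in (4), and each $E_j$ if $m=1$, is $o(R_\nu^k)$, where $k$ is the weight of the corresponding invariant.

**Proposition 6.** *Assume $p\le N$. Every sparse sequence has a subsequence for which there is a holomorphic family $(Q_X,P_X)\in\mathcal V_X$, $|X|<\frac12$, with the following property. For almost every $X$, the point $r_\nu X$ is regular for large $\nu$, and for each coefficient $a$ of weight $j$:*

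- *$R_\nu^{-j}a(r_\nu X)$ tends to the corresponding coefficient of $(Q_X,P_X)$;*
- *$R_\nu^{-j-l}a^{(l)}(r_\nu X)\to0$ for every $l\ge1$.*

*Proof.* We omit $\nu$ from $R$ and $r$. Choose $K_\nu\to\infty$ so slowly that $K_\nu=o(R^N)$ and $K_\nu^2\,\bar n(r,u_2)=o(R^{2N})$. Let $\Omega_\nu$ be the open set of points $|X|<\frac12$ such that $rX$ has distance greater than $K_\nu/R$ from every pole. For large $\nu$, its complement in the disc has area at most
$$\pi K_\nu^2R^{-2N}\bar n(r,u_2)\longrightarrow0.$$

For $X\in\Omega_\nu$ and large $\nu$, Lemma 4 gives $S\le CR$ on the disc of radius $K_\nu/(2R)$ about $rX$. Cauchy's estimate yields
$$R^{-j-l}a^{(l)}(rX)=O(K_\nu^{-l})\qquad(X\in\Omega_\nu). \tag{12}$$

Fix $k<p$. By Lemma 5, the functions $\Lambda_\nu(X)=R^{-N-k}\ell_k(rX)$ are uniformly Lipschitz on $\Omega_\nu$. There they are holomorphic, with derivative $R^{-k-1}(\operatorname{res}Q^{k/p})(rX)$.

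Extend them from $\Omega_\nu$ to uniformly Lipschitz functions on the whole disc. After subtracting constants and passing to a subsequence, they converge uniformly to a function $\Lambda$. The derivatives $\partial_{\bar X}\Lambda_\nu$ are uniformly bounded and vanish on $\Omega_\nu$, so they tend to zero in $L^2$. By Weyl's lemma, $\Lambda$ is holomorphic. For any smooth compactly supported $\chi$,
$$\big\|\partial_X\big(\chi(\Lambda_\nu-\Lambda)\big)\big\|_2=\big\|\partial_{\bar X}\big(\chi(\Lambda_\nu-\Lambda)\big)\big\|_2\longrightarrow0.$$
Thus $\partial_X\Lambda_\nu\to\Lambda'$ in $L^2_{\rm loc}$.

Pass to a subsequence for which this convergence holds almost everywhere for all $k<p$, and for which the areas of the complements of $\Omega_\nu$ are summable. Then almost every $X$ lies in $\Omega_\nu$ for all large $\nu$.

By (10), (12) and induction on $j$, each $R^{-j}u_j(rX)$ converges almost everywhere to a holomorphic function. By (3), with base point $rX$, and (4), so does each $R^{-j}v_j(rX)$. The invariants are weighted homogeneous polynomials in $\hbar$ and the jets. Passing to the limit in them gives $(Q_X,P_X)\in\mathcal V_X$ for almost every $X$, and hence for every $X$. ∎

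## 5. Proof of Theorem C

Suppose no constant $c$ works. For each $\nu$, choose a pair of the relevant kind with $\liminf_{r\to\infty}\bar n(r,u_2)/r^\rho<1/\nu$. Choosing suitable radii $r_\nu$, which may be as large as we wish, gives a sparse sequence. In both cases of the theorem $p\le N$, so Proposition 6 applies.

### The case $m=0$

Every coefficient has weight between $1$ and $\max(p,q)$, and $\max(p,q)<N-1$. By Lemma 3, $(Q_X,P_X)=(\zeta^p,\zeta^q)$ for all $X$. This contradicts $F_{N-1}=X/p$.

### The case $m=1$, $p=2$, $q\ge5$

Here $N=q$ is odd and $N-1>2$. Lemma 3 and the definition of $\mathcal V_X$ force any limit family to be
$$Q_X=\zeta^2,\qquad P_X=\zeta^q+\tfrac12X\zeta . \tag{13}$$
We show that a non-rational solution has a nonzero Stokes multiplier, and that (13) makes this multiplier too small.

**Step 1: Stokes multipliers.** Subtracting a polynomial in $Q$ of degree less than $q/2$ from $P$ changes neither $u_2$ nor the string equation. So we may assume from the outset that $F_n=0$ for odd $n\le q$. Then
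$$\theta(x,z)=\sum_{n=0}^{q-1}\frac{2F_n(x)}{q-n}\,z^{q-n}$$
is odd in $z$, and $\partial_x\theta=z$.

Multiply $\psi$ by $\exp(2\int f(z)\,dz/z)$, with zero constant of integration. By (2), the result $\Psi=(1+O(z^{-1}))e^\theta$ is a formal solution of
$$Q\Psi=z^2\Psi,\qquad z\partial_z\Psi=2P\Psi.$$
So is $\Psi(x,-z)$. The vector $\Phi=(\Psi,\Psi_x)^T$ satisfies $z\partial_z\Phi=2\mathcal A(x,z^2)\Phi$, which has a regular singularity at $z=0$.

Put $Y=\frac12(\Psi+\Psi_x/z,\ \Psi-\Psi_x/z)^T$ and $\sigma_3=\operatorname{diag}(1,-1)$. Then
$$\partial_zY=\mathcal M(x,z)Y,\qquad \mathcal M=2z^{q-1}\sigma_3+\cdots, \tag{14}$$
where $\mathcal M$ is a Laurent polynomial in $z$. Its coefficient of $z^{q-1-n}$ is a universal polynomial of weight $n$ in $\hbar$ and the jets. The two formal solutions give the fundamental matrix $(I+O(z^{-1}))e^{\theta\sigma_3}$.

The logarithmic derivative of its determinant is $O(z^{-2})$. It also equals $\operatorname{tr}\mathcal M=(2\operatorname{tr}\mathcal A-1)/z$. Hence $\operatorname{tr}\mathcal M=0$ and the determinant is $1$.

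By the standard theory of irregular singularities [19], for each odd $j$ there is a unique solution $Y_j$ of (14) that decays on $\arg z=j\pi/q$ and is asymptotic to the first formal column. The expansion is valid in $|\arg z-j\pi/q|<3\pi/(2q)$. For even $j$, put
$$\Delta_j=\det(Y_{j-1},Y_{j+1}).$$
These Stokes multipliers depend only on $j$ modulo $2q$. They are independent of the regular point $x$ by isomonodromy [6]: the normalized solutions $Y_j$ also satisfy the traceless $x$-equation given by $Q\Psi=z^2\Psi$.

**Step 2: if all $\Delta_j$ vanish, then $u_2$ is rational.** In this case neighbouring solutions $Y_{j\pm1}$ are proportional. They have the same asymptotics on a common sector, so they are equal. Thus $Y_1e^{-\theta}$ is single-valued on $\mathbb C^*$ and holomorphic at infinity. It has moderate growth at $0$, so it is a polynomial in $1/z$.

At a regular point $x_0$, the series $\varphi_0=\Psi e^{-\theta}$ and $\varphi_1=\Psi_xe^{-\theta}$ are therefore Laurent polynomials. The determinant identity reads
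$$\varphi_0(z)\varphi_1(-z)-\varphi_1(z)\varphi_0(-z)=-2z. \tag{15}$$
The function $\Psi e^{-\theta(x_0,z)}$ is the wave function of a dressing operator for $Q$. Its space $H$ is $\mathbb C[z^2]\varphi_0+\mathbb C[z^2]\varphi_1$. So $H\subset z^{-D}\mathbb C[z]$ for some $D$. By (15) and Cramer's rule, $z^n\in H$ for all large $n$.

Only finitely many $A_{ab}$ are therefore nonzero. So (6) is a polynomial, and $u_2=2(\log\tau)''$ is rational.

**Step 3: the contradiction.** By Step 2, each pair in our sequence has a nonzero multiplier $\Delta^{(\nu)}$. After passing to a subsequence, its even index $j$ is fixed. Put $\varepsilon_\nu=R_\nu^{-q}$. We choose the radii so large that, in addition to sparseness,
$$\varepsilon_\nu\log|\Delta^{(\nu)}|\longrightarrow0. \tag{16}$$
Then we pass to the subsequence given by Proposition 6.

For small $\delta>0$, consider two paths. Each comes from infinity along the ray $\arg\zeta=\pm\pi/q$ to $\delta e^{\pm i\pi/q}$, and then runs vertically to $\zeta_0=\delta\cos(\pi/q)$. For a polynomial $\vartheta$, put
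$$I_\pm(\vartheta)=\operatorname{Re}\vartheta(\delta e^{\pm i\pi/q})+\int_{\text{vertical segment}}|d\operatorname{Re}\vartheta|.$$
For $\vartheta=2\zeta^q/q-\zeta/4$, the outward derivative of $\operatorname{Re}\vartheta$ on both rays is $-2|\zeta|^{q-1}-\frac14\cos(\pi/q)$. Also,
$$I_\pm(\vartheta)=-\tfrac\delta4\cos(\pi/q)+O(\delta^q).$$
Fix $\delta$ so that $I_\pm(\vartheta)<0$. Monotonicity on the rays and the inequalities $I_\pm<0$ both persist under small changes of the non-leading coefficients.

Let $\omega=e^{ij\pi/q}$, so that $\omega^q=1$. Choose a point $X$ of convergence in Proposition 6, with $\omega X$ so close to $-1/4$ that $\vartheta_\infty=2\zeta^q/q+\omega X\zeta$ lies in this range of small changes.

Substitute $x=r_\nu X$ and $z=\omega R_\nu\zeta$ in (14). By (13), we obtain
$$\varepsilon_\nu\partial_\zeta Y=\mathcal M_\nu Y,\qquad \mathcal M_\nu\to\vartheta_\infty'\sigma_3,\qquad \vartheta_\nu:=\varepsilon_\nu\theta(r_\nu X,\omega R_\nu\zeta)\to\vartheta_\infty .$$
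The convergence is coefficientwise, and the leading terms are fixed.

Perform the first $q$ steps of formal diagonalization at infinity:
$$Y=\Gamma_\nu Z,\qquad \Gamma_\nu=I+\sum_{k=1}^q\Gamma_{\nu,k}\zeta^{-k},$$
with $\Gamma_{\nu,k}$ off-diagonal. Each step inverts only $\operatorname{ad}(2\sigma_3)$. So the $\Gamma_{\nu,k}$ are polynomials in $\varepsilon_\nu$ and the coefficients of $\mathcal M_\nu$, and they vanish when $\mathcal M_\nu$ is diagonal. Hence $\Gamma_{\nu,k}\to0$. By uniqueness of the formal exponents,
$$\varepsilon_\nu Z'=(\vartheta_\nu'\sigma_3+\mathcal E_\nu)Z,\qquad \mathcal E_\nu=O(\zeta^{-2}).$$
For large $\nu$, the matrix $\mathcal E_\nu$ is holomorphic on $|\zeta|\ge\delta/2$, and it tends to zero uniformly on the boundary circle. The maximum principle gives $\|\mathcal E_\nu\|\le o(1)|\zeta|^{-2}$ on this region, which contains both paths.

Let $Z_\pm=\Gamma_\nu^{-1}Y_{j\pm1}$. Along the corresponding path, in the Euclidean norm,
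$$\varepsilon_\nu\,d\log|Z_\pm|\le|d\operatorname{Re}\vartheta_\nu|+\|\mathcal E_\nu\|\,|d\zeta|.$$
At infinity, $\varepsilon_\nu\log|Z_\pm|-\operatorname{Re}\vartheta_\nu\to0$. On the ray, $\operatorname{Re}\vartheta_\nu$ increases in the direction of travel. Integration therefore gives
$$\varepsilon_\nu\log|Z_\pm(\zeta_0)|\le I_\pm(\vartheta_\nu)+o(1).$$
Evaluating the determinant $\Delta^{(\nu)}$ at $\zeta_0$, we conclude that
$$\limsup_\nu\ \varepsilon_\nu\log|\Delta^{(\nu)}|\le I_+(\vartheta_\infty)+I_-(\vartheta_\infty)<0.$$
This contradicts (16). ∎

## 6. Proof of Theorem A

Let $Q=\partial^2+u$ and $D_l=4^l(Q^{l+1/2})_+$. The standard KdV identity [1, Appendix A; 2] is
$$[D_l,Q]=\partial\mathcal L_{l+1}[u].$$
Below, $\hbar$ is a nonzero constant depending only on $g$. A fixed rescaling reduces it to $1$.

For a meromorphic function $f$ and large $r$, we have $\bar n(r,f)\le T(er,f)$. It therefore suffices to bound $T$ from above and $\bar n$ from below.

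**The first hierarchy.** If $u$ solves (I), put
$$P=4^{-g}\Big(D_g+\sum_{l=1}^gs_lD_{l-1}\Big).$$
Differentiating (I) gives $[Q,P]=-4^{-g}$. Theorems B and C apply with $N=2g+3$, so $\rho=(2g+3)/(g+1)$.

**The second hierarchy.** Let $w$ solve (II), and put $u=w'-w^2$. Direct expansion gives
$$(\partial-2w)\,\partial\,(\partial+2w)=\partial^3+4u\partial+2u'. \tag{17}$$
Applying $(\partial-2w)\partial$ to (II), we obtain
$$\partial\Big(\mathcal L_{g+1}+\sum_{l=1}^{g-1}s_l\mathcal L_{l+1}\Big)[u]=xu'+2u.$$
Since $[x\partial,Q]=xu'+2u-2Q$, the operator
$$P=4^{-g}\Big(D_g+\sum_{l=1}^{g-1}s_lD_l-x\partial\Big)$$
satisfies $[Q,P]=-2\cdot4^{-g}Q$. This is a string pair with $N=q=2g+1\ge5$, so $\rho=(2g+1)/g$.

The left side of (II) is odd in $w$. To see this, put $K_l=(\partial+2w)\mathcal L_l[w'-w^2]$ and $I_l=\frac12(K_l'-\mathcal L_{l+1}[w'-w^2])$. By (17),
$$I_l'=wK_l',\qquad K_{l+1}=K_l''-4wI_l,\qquad K_0=w.$$
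By induction, $K_l$ is odd and $I_l$ is even. Thus $-w$ solves (II) with parameter $-\alpha$, and the preceding construction applies to both functions
$$u_\pm=\pm w'-w^2.$$

By Theorem B, $w^2=-(u_++u_-)/2$ and $w'=(u_+-u_-)/2$ are meromorphic on $\mathbb C$. Either $w$ is constant or $w=(w^2)'/(2w')$, so $w$ is meromorphic too. Moreover, $T(r,w)=\frac12T(r,w^2)\le Cr^\rho$ for large $r$.

If $w$ is not rational, then at least one of $u_\pm$ is not rational. Every pole of that function is a pole of $w$. Theorem C gives $\bar n(r,w)\ge cr^\rho$ for all large $r$. ∎
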